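\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uu}{\mathfrak u}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Weyl bounds for the binormal flow]{Weyl bounds, fractal dimension and intermittency for the binormal flow of closed curves with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the binormal flow, and the 1-D Schr\"odinger map solved by its tangent vector, for closed curves with corners and no cusps, for instance polygons. These data have critical regularity, and we assume no smallness, no symmetry and no arithmetic condition on the corners. We prove that at every time and every small scale the mean oscillation of the tangent vector has, up to a subpolynomial factor, the size of a quadratic Weyl sum. Hence the H\"older exponent of the tangent vector at time $t$ is the inverse of the irrationality exponent of $t/2\pi$. We also prove Berry's law for this flow: at almost every time the graph of each component of the tangent vector has dimension $3/2$ over every interval. Finally we show that the flow is intermittent, the time averaged structure functions having the exponents $\min\{p/2,3\}$.
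\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine how rough a closed vortex filament becomes when it starts from a curve with corners. The filament is a curve $\chi(t,\cdot)$ in $\R^3$, parametrized by arclength and moving by the binormal flow
\begin{equation}\label{bf}
\chi_t=\chi_x\times\chi_{xx}.
\end{equation}
Its tangent vector $T=\chi_x$, which in this model is the direction of the vorticity, solves the Schr\"odinger map equation, or continuous Heisenberg chain,
\begin{equation}\label{SM}
T_t=T\times T_{xx},\qquad |T|=1.
\end{equation}
Hasimoto \cite{Ha} found that the curvature vector, read in a parallel frame as a complex function $u$, solves up to a time dependent phase the equation
\begin{equation}\label{NLS}
iu_t+u_{xx}+\tfrac12|u|^2u=0,
\end{equation}
and that solutions of \eqref{NLS} give back solutions of \eqref{bf}. A corner of $\chi$ is a jump of $T$ and a Dirac mass for $u$. This singularity is scale invariant. It lies just outside the subcritical theory of \eqref{NLS}, both on the torus (\cite{Bo}, \cite{GrH}) and on the line (\cite{HGKV}).

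\smallskip

On the line, the evolution of one corner was described in \cite{GRV}. Banica and Vega \cite{BV1} constructed the evolution of polygonal lines whose corners are located at integers and flatten at infinity. They found a conserved energy carried by the high frequencies of $T_x$ (\cite{BV2}), and they proved in \cite{BV3} that its density in frequency can nevertheless grow without bound. The article \cite{BV3} is our starting point. It is motivated by closed polygons, where the waves emitted by the corners interact infinitely many times.

For closed polygons, Jerrard and Smets \cite{JS} constructed generalized solutions in the sense of geometric measure theory. De la Hoz and Vega \cite{DHV} gave formal and numerical evidence that a regular polygon is again a polygon at rational times, and that its tangent vector is a fractal at irrational times. These observations led to the proposal of \eqref{bf} as a model of turbulence, see the survey \cite{DMV}. The rigorous results on multifractality and intermittency in \cite{BV4} and \cite{BENV} concern a limit of vanishing angles, in which the trajectories become Riemann's function and its variants.

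The corresponding linear questions are well understood. Berry \cite{Be} predicted that the free Schr\"odinger evolution of a step function has a graph of dimension $3/2$ at most times. Oskolkov \cite{Os} proved continuity at irrational times, Kapitanski and Rodnianski \cite{KR} related the regularity to the continued fraction of the time, and Rodnianski \cite{Ro} obtained the dimension. Erdo\u gan and Tzirakis \cite{ET} extended the continuity and the dimension to \eqref{NLS} with $u(0)$ of bounded variation, by showing that the nonlinear part of the solution is smoother than the linear one. Chousionis, Erdo\u gan and Tzirakis \cite{CET} applied this to $C^1$ filaments whose curvature has jumps. This is one derivative more than a polygon has, and the observations of \cite{DHV} were left open there. We treat here the critical case.

\smallskip

By a \emph{curve with corners} we mean an arclength parametrized curve $\chi_0$ whose tangent vector $T_0$ is $2\pi$-periodic and satisfies the following conditions:
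\begin{itemize}
\item $T_0$ has bounded variation over a period and its derivative has no Cantor part;
\item $T_0$ has at least one jump, and the angles $\beta_j$ between $T_0(x_j^-)$ and $T_0(x_j^+)$ at the jumps $x_j\in[0,2\pi)$ are less than $\pi$.
\end{itemize}
After a dilation, this includes all closed polygons, planar or skew, that do not fold back at a vertex. A \emph{regularization} of $\chi_0$ is a sequence of smooth arclength parametrized curves that converge to $\chi_0$ in $W^{1,1}(0,2\pi)$ and whose tangent vectors $T_{0,n}$ are $2\pi$-periodic and satisfy, for some $\eta\in(0,1)$ independent of $n$,
\begin{equation}\label{nocusp}
\int_I|T_{0,n}'|\,dx\le\pi-\eta\quad\text{for all intervals $I$ of length $\eta$}.
\end{equation}
One obtains a regularization by letting the tangent vector run along the short geodesic arc at each corner, and then smoothing.

We measure the roughness at scale $h$ by the defect between chord and arc, which is also the mean oscillation of the tangent vector. If $T_I$ is the average of $T(t)$ over $I$,
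\[
\Omega(t,h)^2:=\sup_x\Big(1-\frac{|\chi(t,x+h)-\chi(t,x)|^2}{h^2}\Big)=\sup_{|I|=h}\frac1h\int_I|T(t,x)-T_I|^2dx .
\]
For real $N\geq1$ we set
\begin{equation}\label{w}
w_N(t):=\max_{q\in\mathbb N^*}\big(q+N^2d(q\tau,\Z)\big)^{-\frac12},\qquad\tau:=\frac t{2\pi}.
\end{equation}
This is the classical size of the supremum in $x$ of the Weyl sum $\frac1N\sum_ne^{-n^2/N^2}e^{i(nx-n^2t)}$. It is nonincreasing in $N$, and $(2N)^{-1/2}\le w_N\le1$ by Dirichlet's theorem. We denote by $\mu(\tau)\in[2,\infty]$ the irrationality exponent, that is the supremum of the $\nu$ such that $d(q\tau,\Z)\le q^{1-\nu}$ for infinitely many $q$. With this definition $\mu=\infty$ at rational numbers.

\begin{theorem}\label{th}
Let $\chi_0$ be a curve with corners.

\emph{(i)} The solutions of \eqref{bf} issued from a regularization of $\chi_0$ have a subsequence that converges locally uniformly on $\R^2$, with tangent vectors converging in $C_{loc}(\R;L^2(0,2\pi))$. The limit $\chi$ depends neither on the regularization nor on the subsequence, up to a sliding $x\mapsto x+ct$ of the parameter.

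\emph{(ii)} For all $\varepsilon,t_0>0$ there exist $C,h_0>0$ such that for $|t|\le t_0$ and $0<h\le h_0$
\begin{equation}\label{weyl}
C^{-1}h^{\varepsilon}\,w_{1/h}(t)\le\Omega(t,h)\le Ch^{-\varepsilon}\,w_{1/h}(t).
\end{equation}

\emph{(iii)} As a consequence, for every $t\in\R$ the tangent vector $T(t)$ belongs to $C^\alpha$ if $0<\alpha<1/\mu(\frac t{2\pi})$, and does not belong to $C^\alpha$ if $\alpha>1/\mu(\frac t{2\pi})$.
\end{theorem}

Thus a discontinuous tangent vector becomes H\"older continuous of every order less than $1/2$ at almost every time, and never of an order greater than $1/2$. By the theorem of Jarn\'{\i}k and G\"uting \cite{Gu}, the times at which the exponent equals $\alpha\in[0,\frac12]$ form a set of Hausdorff dimension $2\alpha$. Part (i) serves to specify the solution. Sliding changes neither the curves nor any of our statements. We do not claim uniqueness among all weak solutions.

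The second result concerns the graph of $T$ and the structure functions
\[
S_p(t,h):=\int_0^{2\pi}|T(t,x+h)-T(t,x)|^p\,dx .
\]

\begin{theorem}\label{th2}
Let $T$ be the tangent vector of the evolution of a curve with corners.

\emph{(i)} For all $t_1<t_2$ and $p>0$,
\begin{equation}\label{zeta}
\lim_{h\to0^+}\frac{\log\int_{t_1}^{t_2}S_p(t,h)\,dt}{\log h}=\min\Big\{\frac p2,\,3\Big\}.
\end{equation}
On the other hand, if $\mu(\frac t{2\pi})=2$, and so for almost every $t$, then $S_p(t,h)=h^{\frac p2+o(1)}$ for all $p>0$.

\emph{(ii)} For almost every $t$, for every unit vector $e$ and every bounded interval $I$ of positive length, the graph of $e\cdot T(t)$ over $I$ has upper and lower box dimension $3/2$.
\end{theorem}

A nonlinear dependence of the exponents on $p$, as in \eqref{zeta}, is what is called intermittency in turbulence (\cite{Fr}). The case $p=6$ is a counterpart, for these critical solutions, of Bourgain's $L^6$ estimate \cite{Bo}.

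\smallskip

The proof does not compare the solution with a linear one. The growing Floquet solution of the Lax system at the spectral parameter $iN$ gives a map $r_N$ with values in $\mathbb S^2$ that approximates $T$ at scale $1/N$. The norm $\|T-r_N\|_{L^2}$ is conserved and has size $N^{-1/2}$. To turn this into a pointwise bound we use Galilean transformations. They relate the value of $r_N-r_{2N}$ at $x$ to its values at the points $x-2tm$, $|m|\le N$, for other initial curves. A large value would therefore be repeated many times, in contradiction with the $L^2$ bound. The difficulty is that the initial curve changes with $m$. We overcome it by writing the solution at any point $(t,x)$ in terms of the spectral factorization of a positive matrix function that is \emph{bounded above and below}. This gives analytic dependence on the corners, uniformly in $N$, and a Fourier expansion in the phases of the corners then diagonalizes the Galilean transformations.

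Several ingredients come from earlier work. The Lax pair is Takhtajan's \cite{Ta}, the curve is recovered by Sym's formula \cite{Sy}, and the Floquet theory of closed filaments is studied in \cite{GS}. Solving integrable equations by factorization is classical (\cite{SW}); Toeplitz operators have been used recently for nondecaying or rough data in \cite{KWXZ} and \cite{GL}. The spectral parameter serves as a frequency scale in \cite{HGKV}. Galilean invariance is the basis of the computation of \cite{DHV} for regular polygons. We also use Gallagher's proof of the large sieve \cite{Ga}, and the monomial expansion of holomorphic functions on $l^1$ (see \cite{Le}).

Theorem \ref{th} is proved in \S\ref{sectth} and Theorem \ref{th2} in \S\ref{sectfr}. We write $\|\cdot\|_p$ for the norm of $L^p(0,2\pi)$ and $|\cdot|$ for the Euclidean norm of vectors and matrices. Times satisfy $|t|\le t_0$, and implicit constants may depend on $\eta$ and $t_0$. From \S\ref{sectcorners} on they may also depend on $\chi_0$, and on $\varepsilon$ when it appears.

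\section{Proof of Theorem \ref{th}}\label{sectth}

\subsection{Floquet solutions for smooth curves}

We identify $v\in\R^3$ with the Hermitian matrix $v\cdot\sigma$, where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. Galilean transformations preserve periodicity only up to a rotation. So we consider the set $\mathcal T_\eta$ of pairs $(T_0,\mathcal R)$ such that $T_0:\R\to\mathbb S^2$ is smooth and satisfies \eqref{nocusp}, $\mathcal R\in SU(2)$, and
\begin{equation}\label{twist}
T_0(x+2\pi)=\mathcal R^{-1}T_0(x)\mathcal R .
\end{equation}
Let $g:\R\to SU(2)$ be a parallel frame:
\[
T_0=g^{-1}\sigma_3g,\qquad g'=U(u)g,\qquad U(u):=\frac12\begin{pmatrix}0&u\\-\overline u&0\end{pmatrix},\qquad|u|=|T_0'|.
\]
Then $g(x+2\pi)=e^{i\pi\kappa\sigma_3}g(x)\mathcal R$ for a real number $\kappa$, determined modulo $2$, and $u(x+2\pi)=e^{2\pi i\kappa}u(x)$. A Galilean transformation reduces \eqref{NLS} with datum $u$ to the periodic problem, which has a global smooth solution (\cite{Bo}). Hasimoto's method then gives a global smooth solution $T$ of \eqref{SM} that satisfies \eqref{twist} at all times.

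Equation \eqref{SM} is the compatibility condition of the system
\begin{equation}\label{lax}
\Psi_x=-\tfrac{i\lambda}2T\Psi,\qquad\Psi_t=-\tfrac i2(\lambda\,T\times T_x-\lambda^2T)\Psi .
\end{equation}
Let $\Psi(\lambda;t,x)$ be the solution equal to $I$ at $t=x=0$, and let $M(\lambda):=\mathcal R\Psi(\lambda;0,2\pi)$ be the monodromy. Both are entire in $\lambda$, have determinant one and are unitary for real $\lambda$. Moreover $|M(\lambda)|\lesssim e^{\pi|\Im\lambda|}$ and
\begin{equation}\label{floquet}
\mathcal R\Psi(\lambda;t,x+2\pi)=\Psi(\lambda;t,x)M(\lambda).
\end{equation}
The Floquet solutions are the $\Psi v$ with $v$ an eigenvector of $M$. The \emph{direction} of $\psi\in\mathbb C^2\setminus\{0\}$ is the vector $r\in\mathbb S^2$ such that $r\psi=\psi$. For a vector solution $\psi$ of \eqref{lax}, and with $y=\Im\lambda$, one has
\begin{gather}
r_x=y\,(T-(T\cdot r)r)+\Re\lambda\;T\times r,\label{ric}\\
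\partial_x\log|\psi|=\tfrac y2\,T\cdot r,\qquad\partial_t\log|\psi|=\tfrac y2\,(T\times T_x)\cdot r-\tfrac12\Im(\lambda^2)\,T\cdot r.\label{growth}
\end{gather}

\begin{lemma}\label{angle}
Let $T,\tilde T:\R\to\mathbb S^2$, with $T$ measurable and $\tilde T$ locally absolutely continuous. Let $y>0$, let $r$ solve \eqref{ric} and let $\vartheta$ be the angle between $r$ and $\tilde T$. Then
\begin{equation}\label{anglein}
\vartheta'\le-y\sin\vartheta+H,\qquad H:=|\tilde T'|+|\lambda||T-\tilde T|.
\end{equation}
Suppose that $\int_IH\le\beta$ whenever $|I|=\ell$, and that $\vartheta_0>0$ satisfies $2\vartheta_0+\beta<\pi$ and $y\ell\sin\vartheta_0\ge\beta$. Then $\vartheta(0)\le\vartheta_0$ implies $\vartheta\le\vartheta_0+\beta$ on $[0,\infty)$.

If in addition $T$ and $\tilde T$ satisfy \eqref{twist} and the monodromy has an eigenvalue of modulus greater than one, then the growing Floquet solution satisfies $\vartheta\le\vartheta_0+\beta$ on $\R$.
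\end{lemma}

\begin{proof}
Replacing $T$ by $\tilde T$ in \eqref{ric} makes an error of at most $|\lambda||T-\tilde T|$, and a rotation about $\tilde T$ does not change $\vartheta$. This gives \eqref{anglein}. If $\vartheta(x_0)=\vartheta_0$ and $\vartheta_0\le\vartheta\le\pi-\vartheta_0$ on $[x_0,x]$, then
\[
\vartheta(x)\le\vartheta_0+\beta\Big(1+\frac{x-x_0}\ell\Big)-y(x-x_0)\sin\vartheta_0\le\vartheta_0+\beta<\pi-\vartheta_0,
\]
and the bound follows by continuity. The angle of the growing Floquet solution is periodic, and its direction attracts all the solutions of \eqref{ric} but one. So it inherits the bound.
\end{proof}

\begin{lemma}\label{quasi}
There is $R=R(\eta)>2$ such that for all $(T_0,\mathcal R)\in\mathcal T_\eta$ and $\Im\lambda>R-1$ we can write
\[
M=e^{-i\pi kQ},\qquad Q=2P-I,
\]
where the scalar $k(\lambda)$ and the rank one projection $P(\lambda)$ are holomorphic and
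\begin{equation}\label{kbound}
|k-\lambda-\kappa|\lesssim1,\qquad\Im k\ge1,\qquad|P|\lesssim1 .
\end{equation}
For a fixed pair we have $k=\lambda+\kappa+O(1/y)$ as $y\to\infty$, and the growing and decaying Floquet solutions have directions $T+O(1/y)$ and $-T+O(1/y)$, locally uniformly in $(t,x)$.
\end{lemma}

\begin{proof}
For large $y$ we apply Lemma \ref{angle} with $T=\tilde T=T_0$, $\ell=\eta$, $\beta=\pi-\eta$ and $\vartheta_0=\eta/4$. We get solutions $\psi$ at $t=0$ with $\vartheta\le\pi-\frac{3\eta}4$ on $[0,\infty)$. The vector $\varphi=g\psi$ solves $\varphi'=(U(u)-\frac{i\lambda}2\sigma_3)\varphi$, so
\[
(\log\varphi_1)'=-\frac{i\lambda}2+\frac{u\varphi_2}{2\varphi_1},\qquad\Big|\frac{\varphi_2}{\varphi_1}\Big|=\tan\frac\vartheta2\lesssim1 .
\]
Since $\|u\|_1\lesssim1$, the spectral radius of $M$ is at least $e^{\pi y-C}>1$. Therefore the growing Floquet solution obeys the same bound on $\vartheta$, and its eigenvalue is $e^{-i\pi k}$ with
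\[
k=\lambda+\kappa+\frac i{2\pi}\int_0^{2\pi}\frac{u\varphi_2}{\varphi_1}\,dx .
\]
Together with $\sin(\pi k)Q=\frac i2(M-M^{-1})$ this gives \eqref{kbound}. For a fixed smooth solution we apply Lemma \ref{angle} at time $t$ with $\tilde T=T$, $\ell=1/y$, $\beta=O(1/y)$ and $\vartheta_0=2\beta$. This gives $\vartheta=O(1/y)$, and hence the expansion of $k$. For the decaying solution we reverse $x$.
\end{proof}

\subsection{A representation of the flow by a bounded symbol}

Let $\mathcal D_\eta$ be the set of locally uniform limits of the pairs $(M,k)$ of Lemma \ref{quasi}, all determinations of $\kappa$ being allowed. For these limits $k-\lambda$ still differs from a real constant by $O(1)$, and the other two bounds in \eqref{kbound} persist. The matrix $M$ determines $k$ up to an even integer. We fix $(M,k)\in\mathcal D_\eta$ and a point $(t,x)$, and we set
\[
\Delta:=\tfrac12\tr M=\cos\pi k,\qquad Z:=\tfrac i2(M-M^{-1})=\sin(\pi k)\,Q,\qquad\theta(k):=\tfrac12(kx-k^2t).
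\]
The functions $\Delta$ and $Z$ are entire. On $\R$ we have $-1\le\Delta\le1$ and $Z^*=Z$. We shall construct an entire function that behaves like $e^{i\theta(k)Q}$ for large $\Im\lambda$ and is bounded on $\R$.

There are $c=c(\eta)\in(0,\frac12)$ and points $\xi_j\in[2j,2j+1]$, $j\in\Z$, such that
\[
|1-\Delta^2|\ge c\quad\text{on}\quad\Gamma:=\{|\Im\lambda|>R-1\}\cup\bigcup_j\{|\Re\lambda-\xi_j|<c\}.
\]
Indeed, the real translates of all the functions $1-\Delta^2$ form a normal family, bounded below for $|\Im\lambda|>R-1$. Every limit has finitely many zeros with $0\le\Re\lambda\le1$, so the claim follows by compactness. The same argument, applied to a product, gives points $\xi_j$ that suit two elements of $\mathcal D_\eta$ at once.

We continue $k$ down the vertical strips as a solution of $\cos\pi k=\Delta$. It is real on $\Gamma\cap\R$, so it extends holomorphically to $\Gamma$ with $k(\overline\lambda)=\overline{k(\lambda)}$. On $\Gamma$ we have $|k'|\lesssim1$ for $|\Im\lambda|\le R+1$, and $M=e^{-i\pi kQ}$ with $Q=Z/\sin\pi k$, $Q^2=I$.

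Let $V_j$ be the rectangle $\xi_j<\Re\lambda<\xi_{j+1}$, $|\Im\lambda|<R$. We choose integers $n_j,n_j'$ such that the polynomial $\theta(k)-\pi n_jk-2\pi n_j'$ and its derivative are $O(1)$ at the real point $k(\xi_j)$. Its second derivative is $-t$. Hence
\[
f_j:=\frac{\theta(k)-\pi n_jk-2\pi n_j'}{\sin\pi k}
\]
is holomorphic and bounded on the $c$-neighborhood of $\partial V_j$, uniformly in $j$ and $x$. Away from the contours we define
\begin{equation}\label{f}
f(\lambda):=\sum_j\frac1{2\pi i}\oint_{\partial V_j}f_j(z)\frac{\Lambda(\lambda-z)}{z-\lambda}\,dz,\qquad\Lambda(z):=e^{2\pi iz}\Big(\frac{\sin(\pi z/2)}{\pi z/2}\Big)^2,
\end{equation}
and
\[
\mathcal C:=e^{i\theta(k)Q+ifZ}\quad\text{for }|\Im\lambda|>R,\qquad\mathcal C:=M^{-n_j}e^{ifZ}\quad\text{in }V_j .
\]

\begin{lemma}\label{C}
The function $\mathcal C$ is entire and has determinant one. For $\Im\lambda\ge0$ we have $|fZ|\lesssim(1+\Im\lambda)^{-2}$ and $\log|\mathcal C|\lesssim1+|\lambda|^2$, where only the last constant depends on bounds for $|x|$ and $|k(iR)|$. On $\R$ we have $\mathcal C^*\mathcal C=W$, where
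\begin{equation}\label{W}
W(\lambda):=\exp\Big(\frac{Z(\lambda)}{2\pi}\sum_j\oint_{\partial V_j}f_j(z)\frac{\Lambda(\lambda-z)-\Lambda(z-\lambda)}{z-\lambda}\,dz\Big),\qquad|W^{\pm1}|\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\Lambda(z)|\lesssim e^{-\pi\Im z}(1+|z|)^{-2}$ when $\Im z$ is bounded below. This gives the convergence of \eqref{f} and the bound on $fZ$, the contours being slightly moved when $\lambda$ is close to them. The $j$-th term of \eqref{f} jumps by $f_j$ when $\lambda$ enters $V_j$. So $\tilde f:=f-\sum_j\mathbf 1_{V_j}f_j$ is holomorphic on $\Gamma$. As $e^{i\theta(k)Q}=M^{-n_j}e^{if_jZ}$, we have $\mathcal C=e^{i\theta(k)Q+i\tilde fZ}$ on $\Gamma$, and $\mathcal C$ is entire. The bound on its growth follows from $n_j=O(1+|j|)$. On $\R$ the matrix $M$ is unitary, so $\mathcal C^*\mathcal C=e^{i(f-\overline f)Z}$. This is \eqref{W}, because $\overline{f_j(\overline z)}=f_j(z)$ and $\overline{\Lambda(\overline z)}=\Lambda(-z)$.
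\end{proof}

\begin{lemma}\label{rep}
For each $(M,k)\in\mathcal D_\eta$ and each $(t,x)$ there is a unique entire function $\Phi(\lambda)=\Phi(\lambda;t,x)$ of finite order, with values in $SU(2)$ on $\R$ and $\Phi(0)=I$, such that
\[
A:=\Phi\,e^{i\theta(k)Q}\quad\text{is bounded for }\Im\lambda>R .
\]
It depends continuously on $(M,k,t,x)$, locally uniformly in $\lambda$. For smooth data $\Phi(\lambda;t,x)=\Psi(\lambda;t,x-2\kappa t)$. Moreover, for any choice of $\xi_j,n_j,n_j'$ as above, $B:=\Phi\,\mathcal C$ satisfies
\begin{equation}\label{B}
B^*B=W\ \text{ on }\R,\qquad|B^{\pm1}|\lesssim1\ \text{ for }\Im\lambda\ge0,\qquad A=Be^{-ifZ}\ \text{ for }\Im\lambda>R .
\end{equation}
In particular $|A^{\pm1}|\lesssim1$.
\end{lemma}

\begin{proof}
If $\Phi_1$ and $\Phi_2$ are two such functions, then $\Phi_1\Phi_2^{-1}$ is bounded for $\Im\lambda>R$. It is bounded for $\Im\lambda<-R$ by reflection, and in the remaining strip by the Phragm\'en--Lindel\"of principle. So it equals $I$.

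If $\Phi$ exists, then $B$ is bounded on $\R$ and for $\Im\lambda>R$, hence in the strip between them. So it is bounded in the upper half-plane by its supremum on $\R$. With $\det B=1$ this proves \eqref{B}.

For smooth data let $\Phi=\Psi(\lambda;t,x-2\kappa t)$ and consider the rays $\arg\lambda=\frac\pi3,\frac{2\pi}3$. By Lemma \ref{quasi} the directions of the two Floquet solutions satisfy there $T\cdot r=\pm1+O(|\lambda|^{-2})$ and $(T\times T_x)\cdot r=O(|\lambda|^{-1})$. Integrating \eqref{growth} we get, for unit vectors $v_\pm$ with $Qv_\pm=\pm v_\pm$,
\[
\log|\Phi v_\pm|=\pm\tfrac12\Im\big(\lambda(x-2\kappa t)-\lambda^2t\big)+O(1)=\pm\Im\,\theta(k)+O(1).
\]
Thus $A$, and hence $B=\Phi\,\mathcal C$, is bounded on the two rays. Also $B$ is bounded on $\R$, and has order at most $2$ in the upper half-plane. The Phragm\'en--Lindel\"of principle in three sectors of opening $\pi/3$ shows that $B$ is bounded there. So $\Phi$ has the required properties.

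Finally, \eqref{B} and Lemma \ref{C} give $|A|\lesssim1$ and $\log|\Phi|\lesssim1+|\lambda|^2$ along any convergent sequence of $(M,k,t,x)$ for which $\Phi$ exists. Montel's theorem and uniqueness give the existence on all of $\mathcal D_\eta$ and the continuity.
\end{proof}

The factor $B$ can be computed from $W$. Let $\mathsf T_W$ be the Toeplitz operator with symbol $W$ on the $\mathbb C^2$-valued Hardy space of the upper half-plane. It is positive and $\|\mathsf T_W^{-1}\|\lesssim1$. Let $e_z(\lambda)=\frac i{2\pi(\lambda-\overline z)}$ be the reproducing kernel. The projection of $B^*ve_z$ on the Hardy space is $B(z)^*ve_z$, so for $v,v'\in\mathbb C^2$
\begin{equation}\label{toep}
\mathsf T_W^{-1}(ve_z)=B^{-1}(B(z)^*)^{-1}ve_z,\qquad\langle\mathsf T_W^{-1}(v'e_{z'}),ve_z\rangle=e_{z'}(z)\,\langle K(z,z')v',v\rangle,
\end{equation}
where $K(z,z'):=B(z)^{-1}(B(z')^*)^{-1}$. Since $\det K=1$, we obtain
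\begin{equation}\label{AA}
A(z)^{-1}A(z')=e^{if(z)Z(z)}\,K(z,z')\,\operatorname{adj}K(z',z')\,e^{-if(z')Z(z')} .
\end{equation}

\subsection{Convergence of the smooth solutions}

For $\Im\lambda>R$ let $r(\lambda;t,x)$ be the direction of the range of $\Phi P$. It depends continuously on $(M,k,t,x)$. For smooth data we write from now on $T(t,x)$ for the slid solution $T(t,x-2\kappa t)$. We integrate \eqref{growth} over a period and use \eqref{floquet}. This gives the conservation law
\begin{equation}\label{cons}
\|T(t)-r(\lambda;t)\|_2^2=4\pi\Big(1-\frac{\Im k(\lambda)}{\Im\lambda}\Big)\lesssim\frac1{\Im\lambda}.
\end{equation}
Therefore, if smooth pairs $(M_n,k_n)$ converge, their tangent vectors form a Cauchy sequence in $C_{loc}(\R;L^2_{loc})$. This associates to each element of $\mathcal D_\eta$ a map $T$ with values in $\mathbb S^2$. The identity \eqref{cons}, the equation $\Phi_x=-\frac{i\lambda}2T\Phi$, and \eqref{floquet} for $\Phi$ with $\mathcal R=M(0)$ all pass to the limit.

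Now consider a regularization of $\chi_0$, with $\mathcal R=I$ and $\kappa_n\in[0,2)$. By Gronwall's lemma $M_n$ converges to the monodromy $M$ of $T_0$. By \eqref{kbound}, $\kappa_n$ and $k_n$ converge along a subsequence. Differentiating \eqref{lax} at $\lambda=0$ we get
\[
\chi_n(t,x-2\kappa_nt)=\chi_n(0,0)+2i\,\partial_\lambda\Phi_n(0;t,x),
\]
which converges locally uniformly by Lemma \ref{rep}. The limit is determined by $\chi_0(0)$ and $(M,k)$. Replacing $k$ by $k+2$ amounts to replacing $\kappa_n$ by $\kappa_n+2$, which is a sliding. This proves part (i) of Theorem \ref{th}.

\smallskip

We next introduce the quantity that plays the role of a Littlewood--Paley piece of $T$. From now on $N$ is large. For $|\Im\zeta|<N/2$ we put $z=iN+\zeta$, $z'=2iN+\zeta$ and
\begin{equation}\label{F}
F(\zeta,x):=(I-P(z))A(z)^{-1}A(z')P(z'),\qquad G_N(t,x):=F(0,x),\qquad r_N:=r(iN).
\end{equation}
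By \eqref{floquet} we have $\mathcal RA(\lambda;t,x+2\pi)=A(\lambda;t,x)$. So $F$ belongs to the Banach space $\mathcal X$ of bounded continuous functions that are holomorphic in $\zeta$ and $2\pi$-periodic in $x$. Let $v,v'$ be unit vectors in the ranges of $P(z),P(z')$, and let $\psi=A(z)v$, $\psi'=A(z')v'$. Then
\begin{equation}\label{det}
\det(\psi,\psi')=\det(v,Fv'),\qquad|r(z)-r(z')|=\frac{2|\det(\psi,\psi')|}{|\psi||\psi'|}\approx|F|,
\end{equation}
because $A^{\pm1}$ and $P$ are bounded. From
\begin{equation}\label{Ax}
A_x=-\tfrac{i\lambda}2TA+\tfrac{ik}2AQ
\end{equation}
and $r(z')\psi'=\psi'$ we get
\[
F_x=\tfrac i2\big(k(z)+k(z')+z-z'\big)F+\tfrac i2(z-z')(I-P(z))A(z)^{-1}\big(T-r(z')\big)A(z')P(z').
\]
So when $k-\lambda=O(1)$, as will be the case below, \eqref{cons} gives
\begin{equation}\label{L2}
\|F(\zeta,\cdot)\|_2+N^{-1}\|F_x(\zeta,\cdot)\|_2\lesssim N^{-\frac12}\qquad\text{for }|\Re\zeta|\le N .
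\end{equation}

\subsection{Dependence on the corners}\label{sectcorners}

We may assume that $x=0$ is not a corner of $\chi_0$ and that $T_0(0)=\sigma_3$. For a complex measure $\uu=u\,dx+\sum_ja_j\delta_{x_j}$ on $(0,2\pi)$ we set
\[
M_\uu(\lambda):=e^{-i\pi(\lambda+\kappa)\sigma_3}Y(2\pi),\qquad dY=\frac12\begin{pmatrix}0&e^{i\lambda x}d\uu\\-e^{-i\lambda x}d\overline\uu&0\end{pmatrix}Y,\quad Y(0)=I .
\]
Here each atom contributes the exponential of its matrix. Equivalently, we insert at $x_j$ an interval on which $x$ is frozen and the mass $a_j$ is spread uniformly, and we solve an ordinary differential equation with integrable coefficients. Consider a parallel frame along $T_0$, with the jumps filled by geodesic arcs. It shows that the monodromy of $\chi_0$ is $M_{\uu_0}$, for a measure $\uu_0$ with $|u|=|T_0'|$ and $|a_j|=\beta_j$, and for a real number $\kappa$ that we now fix.

We need three facts on measures of bounded total mass.

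(a) \emph{The function $e^{i\pi\lambda}M_\uu(\lambda)$ is bounded, and Lipschitz in $\uu$ for the total variation norm, uniformly on $\Im\lambda\ge-R-1$.} This follows from Duhamel's formula, since $e^{i\lambda s/2}e^{-i\lambda s\sigma_3/2}=\operatorname{diag}(1,e^{i\lambda s})$. It remains true if $\overline\uu$ is replaced by an independent measure.

(b) \emph{On horizontal strips, $|M_{\uu_1}-M_{\uu_2}|\lesssim\sup_I|\int_Ie^{\pm i\lambda x}d(\uu_1-\uu_2)|+\sup_I|\int_Ie^{\pm i\lambda x}d(\overline\uu_1-\overline\uu_2)|$, the suprema being over intervals and signs.} To see this, write $Y_2^{-1}Y_1-I$ as the integral of its derivative and integrate by parts, using that $Y_1$ and $Y_2$ have bounded variation. In particular, if $\uu_1-\uu_2$ has a density in $C^1_c(0,2\pi)$, then by (a) and the Phragm\'en--Lindel\"of principle
\begin{equation}\label{RL}
e^{i\pi\lambda}(M_{\uu_1}-M_{\uu_2})=O\big((1+|\lambda|)^{-1}\big)\qquad\text{for }\Im\lambda\ge-R-1 .
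\end{equation}

(c) \emph{As $\Im\lambda\to\infty$, $e^{i\pi(\lambda+\kappa)}\tr M_\uu\to\prod_j\cos\frac{|a_j|}2$.} For finitely many atoms and $u=0$ this is seen by expanding the product. The general case follows from \eqref{RL} and (a) by density.

When $M_\uu$ comes from an element of $\mathcal D_\eta$ we fix the determination of $k$, using (c), by
\begin{equation}\label{norm}
k(\lambda)-\lambda-\kappa\to-\frac{i\gamma}\pi\quad\text{as }\Im\lambda\to\infty,\qquad\gamma:=-\sum_j\log\cos\frac{|a_j|}2 .
\end{equation}
Then $k-\lambda=O(1)$. By (a), measures that are close in total variation have uniformly close functions $k$. For $\chi_0$ we have $\gamma>0$, and \eqref{cons} gives $N\|T(t)-r_N(t)\|_2^2\to4\gamma$. (The number $8\gamma$ is the expression of the energy found on the line in \cite{BV2}.) By \eqref{det} and the triangle inequality, the solution issued from $\chi_0$ satisfies
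\begin{equation}\label{GL2}
\|G_N(t)\|_2\approx N^{-\frac12}.
\end{equation}

\begin{lemma}\label{comp}
Suppose that $\uu_0-\uu^\flat$ has a density in $C^1_c(0,2\pi)$ and that $\uu^\flat$ defines an element of $\mathcal D_\eta$. Then the corresponding functions \eqref{F} satisfy $G_N-G_N^\flat=O(N^{-1}\log N)$, uniformly in $x$ and $|t|\le t_0$.
\end{lemma}

\begin{proof}
We use the same $\xi_j,n_j,n_j'$ for both measures. By \eqref{RL} and \eqref{norm}, the differences $k-k^\flat$ and $P-P^\flat$ are $O((1+|\lambda|)^{-1})$ for $\Im\lambda>R-1$, and then on all of $\Gamma$ by continuation. Hence $f_j-f_j^\flat=O((1+|j|)^{-1})$ on $\partial V_j$, and $W-W^\flat=O((1+|\lambda|)^{-1})$ on $\R$. By \eqref{toep} and \eqref{B} we have the pointwise bound $|\mathsf T_W^{-1}(ve_z)|\lesssim|v||e_z|$, and the same for $W^\flat$. The resolvent identity gives, for $z,z'\in\{iN,2iN\}$,
\[
|K(z,z')-K^\flat(z,z')|\lesssim N\int_\R\frac{|W-W^\flat|}{N^2+\lambda^2}\,d\lambda=O\Big(\frac{\log N}N\Big).
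\]
We conclude with \eqref{AA}, since $fZ=O(N^{-2})$ at these points.
\end{proof}

We now take $\eta$ so small that $|\uu_0|$, extended periodically, has mass at most $\pi-2\eta$ on intervals of length $2\eta$. We select $J$ corners $x_1,\dots,x_J$ of $\chi_0$ and finitely many other points $x_i'$, and we consider the polygonal data
\begin{equation}\label{family}
\uu=\sum_{j\le J}\beta_je^{i\phi_j}\delta_{x_j}+\sum_ib_i\delta_{x_i'},\qquad\phi\in(\R/2\pi\Z)^J,\quad\|b\|_{l^1}\le\eta .
\end{equation}
Replacing the Dirac masses by narrow bumps, we see that they define elements of $\mathcal D_\eta$. We complexify this family by allowing complex $\phi$, and by replacing $\overline\uu$ with $\sum\beta_je^{-i\phi_j}\delta_{x_j}+\sum\tilde b_i\delta_{x_i'}$. The \emph{real} points are those with $\phi$ real and $\tilde b=\overline b$.

\begin{lemma}\label{analytic}
There is $\rho\in(0,\eta)$ such that $(\phi,b)\mapsto F$ extends to a bounded holomorphic function with values in $\mathcal X$ on
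\[
\mathcal U_\rho:=\big\{\max_j|\Im\phi_j|<\rho,\ \|b\|_{l^1}+\|\tilde b\|_{l^1}<\rho\big\}.
\]
The number $\rho$ and the bound depend only on $\chi_0$, $\eta$ and $t_0$.
\end{lemma}

\begin{proof}
We fix $(\zeta,x)$ and a real point $(\phi^0,0,0)$, and we keep the $\xi_j,n_j,n_j'$ chosen for that point. For complex parameters at distance $O(\rho)$ from it, in the $l^\infty\times l^1\times l^1$ norm, $e^{i\pi\lambda}M$ changes by $O(\rho)$ on $\Im\lambda\ge-R-1$. This follows from (a) and $\sum\beta_j<\infty$. On $\Gamma\cap\{\Im\lambda>-R-1\}$ we thus have $|\Delta-\Delta^0|\lesssim\rho|\sin\pi k^0|$. For small $\rho$ the equation $\cos\pi k=\Delta$ has there a unique solution $k=k^0+O(\rho)$, holomorphic in $\lambda$ and in the parameters.

We define $Z$, $P$, $f_j$, $f$ and $W$ by the same formulas as before. They are holomorphic in the parameters, $P$ and $fZ$ remain bounded, and $\|W-W^0\|_{L^\infty(\R)}\lesssim\rho$. So $\mathsf T_W$ is invertible by a Neumann series, and the second identity in \eqref{toep} defines $K(z,z')$ and $K(z',z')$ holomorphically. They are bounded, because $\|e_z\|^2\approx\|e_{z'}\|^2\approx|e_{z'}(z)|\approx1/N$. Then \eqref{AA} and \eqref{F} define a bounded holomorphic function. At real points it is $F$, since \eqref{B} holds for any admissible choice of $\xi_j,n_j,n_j'$.

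These local extensions agree on the real points, so they glue together. The result is uniformly bounded and holomorphic for each $(\zeta,x)$, hence holomorphic for the supremum norm. Its Taylor coefficients at real points are uniform limits of finite differences of values at real points. So it takes values in $\mathcal X$.
\end{proof}

\subsection{Diagonalizing the Galilean transformations}

Let $\uu$ be as in \eqref{family} and let $m$ be an even integer. The measure $e^{imx}\uu$ belongs to the same family, and it gives the pair $(M(\cdot+m),k(\cdot+m)-m)$. Making the dependence of $\theta$ on $(t,x)$ explicit, we have
\[
\theta_{t,x}(k+m)=\theta_{t,x-2tm}(k)+\tfrac12(mx-m^2t).
\]
The uniqueness in Lemma \ref{rep} then gives $\Phi_\uu(\lambda+m;t,x)=\Phi_\uu(m;t,x)\,\Phi_{e^{imx}\uu}(\lambda;t,x-2tm)$, and therefore
\begin{equation}\label{gal}
F_\uu(\zeta+m,x)=e^{i(mx-m^2t)}F_{e^{imx}\uu}(\zeta,x-2tm).
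\end{equation}

We write $w=w_N(t)$. We define the seminorm $\sn F$ on $\mathcal X$ as the supremum, over $|\Re\zeta|\le N$ and $s,x\in\R$, of
\[
N^{\frac12}\|F(\zeta,\cdot)\|_2+\frac{\|F(\zeta,\cdot+s)-F(\zeta,\cdot)\|_2}{N^{\frac12}(|s|+N^{-2})}+\frac1w\Big(\frac1N\sum_{|m|\le N}|F(\zeta,x-2tm)|^2\Big)^{\frac12}.
\]

\begin{lemma}\label{dec}
For each $\varepsilon>0$ there is $\delta>0$, independent of $J$ and of the points $x_i'$, with the following property. For the data \eqref{family} with $\|b\|_{l^1}\le\delta$ we have $F=\sum_\nu F_\nu$ in $\mathcal X$, where
\begin{gather}
F_\nu(\zeta+m,x)=e^{i(m(x+s_\nu)-m^2t)}F_\nu(\zeta,x-2tm)\qquad\text{for all }m\in2\Z,\label{cov}\\
\sn{F_\nu}\le c_\nu N^\varepsilon,\qquad\sup_{|\zeta|\le N/4,\ x\in\R}|F_\nu(\zeta,x)|\lesssim c_\nu N^\varepsilon w.\label{piece}
\end{gather}
The real numbers $s_\nu$ and $c_\nu$ do not depend on $t$ and $N$, and $\sum_\nu c_\nu\le C(\varepsilon,J)$ uniformly in $b$ and in the points $x_i'$.
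\end{lemma}

\begin{proof}
We first show that $\sn F\lesssim1$ at real points. For the first two terms this is \eqref{L2}. For the third, the points $(m/N,N(2\tau m-l))$, $m,l\in\Z$, form a unimodular lattice. By \eqref{w} its nonzero vectors have length $\gtrsim1/(Nw^2)$. So it has $O(1+Nw^2)=O(Nw^2)$ points in any disc of bounded radius. This means that the arcs of $\R/2\pi\Z$ of length $2/N$ centered at the points $x-2tm$, $|m|\le N$, overlap at most $O(Nw^2)$ times. We use on each of these arcs $I$ the inequality
\[
\sup_I|F|^2\lesssim\int_I\big(N|F|^2+N^{-1}|F_x|^2\big)dx .
\]
Summing, we get $\sum_m|F(\zeta,x-2tm)|^2\lesssim Nw^2$ from \eqref{L2}.

On $\mathcal U_\rho$ we have $\sn F\lesssim N^2$ by Lemma \ref{analytic}. Let $\rho'\ll\rho$ and write a point of $\mathcal U_{\rho'}$ as $X_1+iX_2$ with $X_1,X_2$ real. The function $\omega\mapsto\log\sn{F(X_1+\omega X_2)}$ is subharmonic on the disc $|\omega|<\rho/\rho'-1$. It is at most $C$ on the real diameter and at most $C+2\log N$ everywhere. In the upper half-disc, the harmonic measure of the semicircle seen from $\omega=i$ is $O(\rho'/\rho)$. Hence, for a suitable $\rho'=\rho'(\varepsilon)$,
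\[
\sn F\lesssim N^\varepsilon\quad\text{on }\mathcal U_{\rho'} .
\]

We expand $F$ in Fourier series in $\phi$ and in power series in $(b,\tilde b)$. For $\nu=(l,\alpha)$, with $l\in\Z^J$ and $\alpha$ a multi-index, let $F_\nu$ be the term containing $e^{il\cdot\phi}(b,\overline b)^\alpha$. We apply Cauchy's estimates with radii $\rho'\alpha_i/|\alpha|$ and use $|\alpha|^{|\alpha|}/\alpha^\alpha\le e^{|\alpha|}|\alpha|!/\alpha!$. This gives the first bound in \eqref{piece} with
\[
c_\nu=Ce^{-\rho'\|l\|_{l^1}}\Big(\frac e{\rho'}\Big)^{|\alpha|}\frac{|\alpha|!}{\alpha!}\,|(b,\overline b)^\alpha| .
\]
By the multinomial formula $\sum c_\nu\le C(\varepsilon,J)$ if $\delta\le\rho'/(4e)$. The same estimate in the supremum norm gives the convergence in $\mathcal X$.

When $\uu$ is multiplied by $e^{imx}$, the monomial $e^{il\cdot\phi}(b,\overline b)^\alpha$ is multiplied by $e^{ims_\nu}$, where $s_\nu$ is an integer combination of the $x_j$ and $x_i'$. Identifying coefficients in \eqref{gal} gives \eqref{cov}. Finally, for $|\zeta_0|\le N/4$, the mean value inequality and \eqref{cov} give, with area integrals,
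\[
|F_\nu(\zeta_0,x)|^2\lesssim\frac1{N^2}\int_{|\zeta|<\frac N2}|F_\nu(\zeta,x)|^2\le\frac1{N^2}\int_{\substack{0\le\Re\zeta\le2\\|\Im\zeta|<N/2}}\ \sum_{|m|\le N}|F_\nu(\zeta,x-2tm)|^2\lesssim w^2\sn{F_\nu}^2 .\qedhere
\]
\end{proof}

We apply this lemma to $\chi_0$ through the following \emph{reduction to polygons}. Given $\varepsilon$, take $\delta$ small and as in Lemma \ref{dec}. Choose $J$, and subtract from $\uu_0$ a density in $C^1_c(0,2\pi)$, so that the remaining measure $\uu^\flat$ consists of the atoms at $x_1,\dots,x_J$ and of a part of mass at most $\delta$. Truncate the atoms of this part and discretize its density on finer and finer grids. This gives data \eqref{family} with $\|b\|_{l^1}\le\delta$. By (b) their monodromies converge to $M_{\uu^\flat}$, so $\uu^\flat$ defines an element of $\mathcal D_\eta$. Their functions $k$ converge to the determination \eqref{norm} of $k^\flat$, since they are within $O(\delta)$ of it. By Lemma \ref{rep} their functions $G_N$ converge uniformly to $G_N^\flat$, and by Lemma \ref{comp} this differs from the $G_N$ of $\chi_0$ by $O(N^{-1}\log N)$.

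\begin{lemma}\label{G}
For every $\varepsilon>0$ the solution issued from $\chi_0$ satisfies, for large $N$,
\[
N^{-\varepsilon}w_N(t)\lesssim\|r_N(t)-r_{2N}(t)\|_\infty\lesssim N^\varepsilon w_N(t).
\]
\end{lemma}

\begin{proof}
By \eqref{det} we have to estimate $\|G_N\|_\infty$. The upper bound follows from \eqref{piece} and the reduction to polygons, since $w\gtrsim N^{-1/2}$.

For the lower bound we show that each piece $G_\nu:=F_\nu(0,\cdot)$ of a polygon is concentrated on a small set. Let $\varepsilon<1/4$, let $q$ attain the maximum in \eqref{w}, and let $L=\lfloor N^{1-2\varepsilon}w^2\rfloor$. We have $q\le w^{-2}$ and $d(q\tau,\Z)\le(Nw)^{-2}$. So for $m=2ql$ with $0\le l\le L$,
\[
m\le2N^{1-2\varepsilon},\qquad d(2tm,2\pi\Z)\lesssim N^{-1-2\varepsilon},\qquad d(m^2t,2\pi\Z)\lesssim N^{-4\varepsilon}.
\]
Cauchy's estimate in $\zeta$ gives $\|F_\nu(m,\cdot)-G_\nu\|_2\lesssim mN^{-3/2}\sn{F_\nu}$. With \eqref{cov} and the second term of the seminorm we obtain
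\[
\|(e^{2iql(x+s_\nu)}-1)G_\nu\|_2\lesssim c_\nu N^{-\frac12-\varepsilon},\qquad0\le l\le L .
\]
Let $E_\nu\subset(0,2\pi)$ be the set where the average of $e^{2iql(x+s_\nu)}$ over these $l$ has modulus greater than $1/2$. Its measure is $O(\frac1{L+1})=O(N^{2\varepsilon-1}w^{-2})$. Averaging the last estimate, and using the Cauchy--Schwarz inequality on $E_\nu$, we get
\[
\|G_\nu\|_{L^2(E_\nu^c)}\lesssim c_\nu N^{-\frac12-\varepsilon},\qquad\|G_\nu\|_{L^1(E_\nu)}\lesssim c_\nu N^{2\varepsilon-1}w^{-1}.
\]
We take the scalar product of $G_N=\sum G_\nu$ with $G_N$ and use \eqref{L2}:
\[
\|G_N\|_2^2\lesssim N^{2\varepsilon-1}w^{-1}\|G_N\|_\infty+N^{-1-\varepsilon}.
\]
By the reduction to polygons this holds for $\chi_0$ as well. Then \eqref{GL2} gives $\|G_N\|_\infty\gtrsim N^{-2\varepsilon}w$.
\end{proof}

\subsection{Proof of the Weyl bounds}

We return to the solution issued from $\chi_0$ and put $N=1/h$. Let $N'=2^jN\in[N^3,2N^3)$. By Lemma \ref{G}, the monotonicity of $w_N$ and \eqref{cons},
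\begin{equation}\label{tele}
\|r_{N'}-r_N\|_\infty\lesssim N^\varepsilon w_N,\qquad\|T-r_{N'}\|_2^2\lesssim N^{-3}.
\end{equation}
By \eqref{ric} we have $|\partial_xr_N|\le N|T-r_N|$. So on every interval $I$ of length $h$
\begin{equation}\label{osc}
\operatorname*{osc}_Ir_N\le\Big(\frac1h\int_I|T-r_N|^2dx\Big)^{\frac12}\lesssim N^\varepsilon w_N .
\end{equation}
This proves the upper bound in \eqref{weyl}. The lower bound follows from Lemma \ref{G} and the first estimate of the next lemma. In it we set
\[
\mathcal E(t,h):=\sum_{n\in\Z}\min\{1,n^2h^2\}\,|\widehat T(t,n)|^2 .
\]

\begin{lemma}\label{conv}
For small $h=1/N$ we have $\|r_N-r_{2N}\|_\infty\lesssim\Omega(t,h)$ and $\mathcal E(t,h)\approx h$.
\end{lemma}

\begin{proof}
Let $T_h$ be the convolution of $T$ with a standard mollifier supported in $[-h/4,h/4]$, and write $\Omega=\Omega(t,h)$, $\mathcal E=\mathcal E(t,h)$. For $|I|=h$ we have
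\[
\|1-|T_h|\|_\infty+h\|T_h'\|_\infty+\frac1h\int_I|T-T_h|\,dx\lesssim\Omega,\qquad\|T-T_h\|_2^2+h^2\|T_h'\|_2^2\lesssim\mathcal E .
\]
Also $\mathcal E\lesssim\|T-r_N\|_2^2+h^2\|\partial_xr_N\|_2^2\lesssim h$. Let $c_0$ be a small constant. If $\Omega>c_0$ the first estimate is trivial, and Poincar\'e's inequality on $I$ gives $\mathcal E\gtrsim h\Omega^2\gtrsim h$.

If $\Omega\le c_0$ we apply Lemma \ref{angle} with $\tilde T=T_h/|T_h|$, $\lambda\in\{iN,2iN\}$, $\ell=h$, $\beta=C\Omega$ and $\vartheta_0=2\beta$. It shows that $r_N$ and $r_{2N}$ make an angle $\vartheta\lesssim\Omega$ with $\tilde T$, which gives the first estimate. Moreover \eqref{anglein} becomes $\vartheta'\le-N\vartheta/2+H$. We multiply by $\vartheta$ and integrate over a period, and get $\|\vartheta\|_2^2\lesssim h^2\|H\|_2^2\lesssim\mathcal E$. Hence $\mathcal E\gtrsim\|r_N-r_{2N}\|_2^2\gtrsim h$ by \eqref{GL2}.
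\end{proof}

It remains to prove (iii). By Campanato's theorem \cite{Ca}, for $0<\alpha<1$ we have $T(t)\in C^\alpha$ if and only if $\Omega(t,h)=O(h^\alpha)$. If $\nu>\mu(\tau)$, then $d(q\tau,\Z)\ge cq^{1-\nu}$ for all $q$, and so $w_N=O(N^{-1/\nu})$. If $1<\nu<\mu(\tau)$, then $d(q\tau,\Z)\le q^{1-\nu}$ for infinitely many $q$, and $w_N\ge2^{-1/2}N^{-1/\nu}$ for $N=q^{\nu/2}$. Thus (iii) follows from \eqref{weyl}, and Theorem \ref{th} is proved.

\section{Structure functions and fractal dimension}\label{sectfr}

\subsection{Proof of the anomalous scaling}

We write $\delta_hT(x)=T(x+h)-T(x)$. For a large constant $L$, Lemma \ref{conv} gives
\[
h\gtrsim\mathcal E(t,h)\gtrsim S_2(t,h)\gtrsim\sum_{|n|\le1/h}n^2h^2|\widehat T(t,n)|^2\ge\frac{\mathcal E(t,Lh)-\mathcal E(t,h)}{L^2}\gtrsim h .
\]
So $S_2(t,h)\approx h$ uniformly in $|t|\le t_0$. If $\mu(\tau)=2$, then $\|\delta_hT\|_\infty\le h^{1/2-o(1)}$ by Theorem \ref{th}, and H\"older's inequality gives $S_p(t,h)=h^{p/2+o(1)}$ for all $p>0$.

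We turn to the time averages. By \eqref{tele} and \eqref{osc} we have $\|\delta_hr_{N'}\|_\infty\lesssim N^\varepsilon w_N$ and $\|\delta_hr_{N'}\|_2^2\lesssim h$. Hence $S_6(t,h)\lesssim h^{1-4\varepsilon}w_N(t)^4+h^3$. Moreover
\[
\int_0^{2\pi}w_N(t)^4\,dt\lesssim\sum_{q\ge1}\int_0^{1/2}\frac{ds}{(q+N^2s)^4}\lesssim N^{-2}.
\]
Therefore $\int_{t_1}^{t_2}S_6\,dt\lesssim h^{3-4\varepsilon}$. Together with $S_2\approx h$, H\"older's inequality gives \eqref{zeta} for $p\le6$. As $|\delta_hT|\le2$, we also get $\int_{t_1}^{t_2}S_p\,dt\lesssim h^{3-4\varepsilon}$ for $p>6$.

For the reverse inequality we fix $t_*\in(t_1,t_2)\cap2\pi\mathbb Q$. Let $|t-t_*|\le h^2$ and $\ell=h^{1-\varepsilon}$. Then $w_{1/\ell}(t)\gtrsim1$, with a constant depending on $t_*$. By \eqref{weyl} there is an interval $I$ of length $\ell$ on which the mean oscillation of $T(t)$ is $\gtrsim h^{\varepsilon/4}$. The function $\delta_h\chi/h$ has derivative $\delta_hT/h$, and $\|T-\delta_h\chi/h\|_2^2\lesssim h$. Hence
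\[
h^{\varepsilon/4}\lesssim\Big(\frac h\ell\Big)^{\frac12}+\frac1h\int_I|\delta_hT|\,dx .
\]
The first term on the right is $h^{\varepsilon/2}$ and can be absorbed. H\"older's inequality gives $S_p(t,h)\gtrsim\ell^{1-p}h^{p(1+\varepsilon/4)}\ge h^{1+2p\varepsilon}$. Integrating over $|t-t_*|\le h^2$ we get $\int_{t_1}^{t_2}S_p\,dt\gtrsim h^{3+2p\varepsilon}$. This proves part (i) of Theorem \ref{th2}.

\subsection{Homogeneity and isotropy of the small scales}

To treat every interval and every component, we show that the energy at scale $1/N$ spreads over the whole curve and has no preferred direction. Let $\Pi$ be the projection on the Fourier modes $|n|\le N^{3/4}$.

\begin{lemma}\label{iso}
For almost every $t$ the following holds as $N\to\infty$ along the powers of two.

\emph{(a)} For every continuous periodic $\varrho\ge0$ that is not identically zero, $\liminf N\int_0^{2\pi}\varrho\,|G_N|^2dx>0$.

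\emph{(b)} If $G$ and $G'$ are any two entries of $G_N$, then $\|\Pi(GG')\|_2=o(1/N)$.
\end{lemma}

\begin{proof}
Let $\varepsilon=1/100$ and let $\mathcal G_N$ be the set of $|t|\le t_0$ with $w_N(t)\le N^{-1/2+\varepsilon}$. Almost every $t\in[-t_0,t_0]$ belongs to $\mathcal G_N$ for all large $N$. Consider first a polygon as in Lemma \ref{dec} and $t\in\mathcal G_N$. Let $g_\nu$ be an entry of $F_\nu(0,\cdot)$ divided by $c_\nu N^{-1/2+2\varepsilon}$. By \eqref{cov}, \eqref{piece} and Cauchy's estimate in $\zeta$,
\begin{equation}\label{gnu}
|g_\nu|\lesssim1,\qquad g_\nu(x)=e^{i(m(x+s_\nu)-m^2t)}g_\nu(x-2tm)+O(|m|/N)\quad\text{for even }|m|\le N/8 .
\end{equation}

Let $H=g_\nu\overline{g_{\nu'}}$ and $n\ne0$. From \eqref{gnu} we get
\[
\widehat H(n)\big(1-e^{im(s_\nu-s_{\nu'}-2tn)}\big)=O(|m|/N).
\]
We average over the even $m\in[0,N^{1/2}]$. This gives $|\widehat H(n)|\lesssim N^{-1/2}$, except when $d(s_\nu-s_{\nu'}-2tn,\pi\Z)\lesssim N^{-1/2}$. These exceptional times have measure $O(N^{-1/2})$. As $s_\nu$ and $c_\nu$ do not depend on $t$, we can integrate in $t$ and sum over $\nu,\nu'$:
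\begin{equation}\label{hom}
\int_{\mathcal G_N}\big|\widehat{|G_N|^2}(t,n)\big|\,dt\lesssim N^{-\frac32+4\varepsilon}.
\end{equation}

Next let $H=g_\nu g_{\nu'}$, where the two entries may be different. By \eqref{gnu} the sequences $|\widehat H(n)|$ and $|\widehat H(n-2m)|$ differ by $O(|m|/N)$ in $l^2$. We take $m=2l\lceil N^{3/4}\rceil$ with $0\le l\le N^{1/6}$, so that $m/N\lesssim N^{-1/12}$. The translates of $[-N^{3/4},N^{3/4}]$ by these numbers $-2m$ are disjoint. On one of them the $l^2$ norm of $\widehat H$ is $O(N^{-1/12})$. Hence $\|\Pi H\|_2\lesssim N^{-1/12}$, and after summation
\begin{equation}\label{isot}
\|\Pi(GG')\|_2\lesssim N^{-\frac{13}{12}+4\varepsilon}\qquad\text{for }t\in\mathcal G_N .
\end{equation}

By the reduction to polygons, \eqref{hom} and \eqref{isot} hold for $\chi_0$. The second gives (b). By the first, for almost every $t$ all the nonzero Fourier modes of $N|G_N|^2$ tend to zero along the powers of two. The mean of $N|G_N|^2$ is bounded above and below by \eqref{GL2}. Approximating $\varrho$ uniformly by trigonometric polynomials we obtain (a).
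\end{proof}

\subsection{Proof of Berry's law}

We fix a time as in Lemma \ref{iso} with $\mu(\tau)=2$, a unit vector $e$ and an interval $I$, which we may take of length less than $2\pi$. Constants may now depend on these, $N$ is a large power of two and $\varepsilon>0$ is arbitrarily small. Since $T(t)\in C^{1/2-\varepsilon}$, the upper box dimension of the graph is at most $3/2$.

By Lemma \ref{G} we have $\|T-r_N\|_\infty\lesssim N^{-1/2+\varepsilon}$. So \eqref{ric} reads $\partial_xr_N=N(T-r_N)+O(N^{2\varepsilon})$, and solving this linear equation we find
\begin{equation}\label{filter}
(r_{2N}-r_N)(x)=\int_0^\infty N(2e^{-2Ns}-e^{-Ns})\big(T(x-s)-T(x)\big)ds+O(N^{-1+2\varepsilon}).
\end{equation}
By \eqref{filter} and Lemma \ref{iso}(a), $T$ is not constant on any interval. Hence there is a smooth periodic function $0\le\varrho\le1$, not identically zero, whose support lies modulo $2\pi$ in the interior of $I$ and does not meet the set $\{T=\pm e\}$.

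Let $\psi,\psi'$ be as in \eqref{det} with $\zeta=0$; they are periodic because $\mathcal R=I$. Let $D=\det(\psi,\psi')$ and $\psi^\perp=(-\overline\psi_2,\overline\psi_1)$. By \eqref{det}, $D$ is a linear combination of the entries of $G_N$ with bounded coefficients independent of $x$, and $|D|\approx|G_N|\lesssim N^{-1/2+\varepsilon}$. The vector $\psi'$ is proportional to $\psi+\frac D{\psi^*\psi'}\psi^\perp$, so
\[
e\cdot(r_{2N}-r_N)=\Re(D\Theta)+O(|D|^2),\qquad\Theta:=\frac{2\,\psi^*e\,\psi^\perp}{|\psi|^2\,\psi^*\psi'},\qquad|\Theta|\approx|e\times r_N| .
\]
By \eqref{Ax} we have $\psi_x=\frac N2(T-r_N)\psi+\frac i2(k(iN)-iN)\psi$, and similarly for $\psi'$. With \eqref{cons} this gives $\|\Theta_x\|_2\lesssim N^{1/2}$, and so $\|(1-\Pi)(\varrho\Theta^2)\|_2\lesssim N^{-1/4}$. By Lemma \ref{iso}(b),
\[
\Big|\int_0^{2\pi}\varrho\,D^2\Theta^2dx\Big|\lesssim\|\Pi(D^2)\|_2+N^{-\frac14}\|D^2\|_2=o(1/N).
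\]
Since $|\Theta|\gtrsim1$ on the support of $\varrho$, Lemma \ref{iso}(a) now gives
\[
\int_0^{2\pi}\varrho\,|e\cdot(r_{2N}-r_N)|^2dx=\frac12\int_0^{2\pi}\varrho\,|D|^2|\Theta|^2dx+o(1/N)\gtrsim\frac1N .
\]

Let $\Sigma_N$ be the sum of the oscillations of $e\cdot T$ over the intervals $[\frac jN,\frac{j+1}N]$ contained in $I$. For small $s>0$ we have $\int_0^{2\pi}\varrho\,|e\cdot(T(x-s)-T(x))|\,dx\le(s+\frac1N)\Sigma_N$, and the other values of $s$ contribute an exponentially small term to \eqref{filter}. Using $\|r_{2N}-r_N\|_\infty\lesssim N^{-1/2+\varepsilon}$ we conclude that
\[
N^{-\frac12-\varepsilon}\lesssim\int_0^{2\pi}\varrho\,|e\cdot(r_{2N}-r_N)|\,dx\lesssim\frac{\Sigma_N}N+N^{-1+2\varepsilon}.
\]
So the graph of $e\cdot T$ over $I$ meets at least $N\Sigma_N\gtrsim N^{3/2-\varepsilon}$ squares of the grid of mesh $1/N$. This holds for every large power of two, so the lower box dimension is at least $3/2$. Theorem \ref{th2} is proved.

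\end{document}
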